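\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\pH}{{}^{p}\!H}

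\title{On representations of $\GL_{2n+1}(F)$ with a symplectic period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a $p$-adic field. For every irreducible admissible representation of $\GL_{2n+1}(F)$ we give a formula for the dimension of its space of $\Sp_{2n}(F)$-invariant linear forms, and for the higher Ext groups. The formula is in terms of the variety of splittings of the Langlands parameter into summands of dimensions $n+1$ and $n$. We evaluate it for all regular representations with irreducible square, in particular for ladder representations, and for a family of unitary representations.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic $0$, let $G=\GL_{2n+1}(F)$, and embed $H=\Sp_{2n}(F)$ in the upper left corner of $G$. A symplectic period on a representation $\pi$ of $G$ is a non-zero element of $\Hom_H(\pi,\C)$. This paper computes the dimension of that space for all $n$ and all irreducible admissible $\pi$.

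The question was first asked for $\GL_{2n}(F)$. There Heumos and Rallis \cite{HR} proved multiplicity one, and Offen and Sayag \cite{OS1,OS2} treated the unitary representations. Mitra \cite{Mi} posed the problem for the whole admissible dual and solved it for $\GL_4(F)$ and $\GL_6(F)$. Ladder representations were treated in \cite{MOS}. Shtotland \cite{Sh} described the Iwahori component of the Schwartz space on the dual side, and obtained a sheaf-theoretic criterion for distinction in that component.

In odd dimension multiplicity one fails. The expected relative Langlands dual \cite{BSV} is $T^*(\GL_{2n+1}/\GL_{n+1}\times\GL_n)$. This duality was studied globally by Lu, Wang and Xi \cite{LWX}, and for Weyl group representations by Kapon and Shtotland \cite{KaS}. Mukherjee \cite{Mu} found the Plancherel formula of $H\backslash G$, classified the tempered representations of $\GL_5(F)$ with a symplectic period, and conjectured the tempered classification in general.

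Our answer uses the following notation. Let $\fs$ be the cuspidal support of $\pi$, and let $V=\bigoplus_\rho V_\rho$ be a complex vector space in which $\dim V_\rho$ is the multiplicity of $\rho$ in $\fs$. Put $\nu=|\det|$ and
$$E=\{N\in{\rm End}\,V: NV_{\nu\rho}\subset V_\rho\ \text{for all }\rho\},\qquad G_V=\prod_\rho\GL(V_\rho).$$
The $G_V$-orbits $O_\fm\subset E$ are indexed by the multisegments $\fm$ with support $\fs$. So are the irreducible representations, both in the Langlands form $Q(\fm)$ and in the Zelevinsky form $Z(\fm)$. The \emph{signature} of an involution $\sigma\in G_V$ is $\sum_\rho\deg\rho\cdot{\rm tr}(\sigma|V_\rho)$. Set
$$Y=\{(\sigma,N)\in G_V\times E:\sigma^2=1,\ \sigma\text{ has signature }1,\ \sigma N=N\sigma\},$$
and let $p:Y\to E$ be the projection. Fix $N\in O_\fm$. Then $C=p^{-1}(N)$ is the variety of splittings of the Langlands parameter of $Q(\fm)$ into summands of dimensions $n+1$ and $n$.

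The conormal space of $O_\fm$ at $N$ consists of the operators $\xi$ with $\xi V_\rho\subset V_{\nu\rho}$ and $\xi N=N\xi$. Take $\xi$ generic in it. Let $\mathsf B$ be a small closed ball around $N$ in a normal slice to $O_\fm$. The Milnor fibre is
$$\mathsf F=\{N'\in\mathsf B:{\rm tr}\,\xi(N'-N)=\eta\},$$
where $\eta\neq0$ is much smaller than the radius of $\mathsf B$.

\begin{theorem}\label{main}
Let $\pi=Q(\fm)$ be any irreducible admissible representation of $\GL_{2n+1}(F)$.
\begin{enumerate}
\item The dimension of $\Hom_H(\pi,\C)$ equals that of the kernel of the restriction map
$$H^*_c(C)\cong H_c^*(p^{-1}\mathsf B)\longrightarrow H^*_c(p^{-1}\mathsf F).$$
\item For all $i\geq0$,
$$\dim\Ext^i_H(\pi,\C)=\sum_j\big[\Gr^W_{j-i}\,\pH^j(p_!\Q_Y):\IC_\fm\big].$$
Here $W$ is the weight filtration, $\IC_\fm$ is the intersection complex of $\overline{O_\fm}$, and the bracket is the multiplicity in the underlying perverse sheaf.
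\end{enumerate}
Both statements hold for $\pi=Z(\fm)$ if the condition $\sigma N=N\sigma$ is replaced by $\sigma N=-N\sigma$.
\end{theorem}

This gives bounds that involve no Milnor fibre. Put $C_\xi=\{\sigma\in C:\sigma\xi=-\xi\sigma\}$. A \emph{colouring} of $\fm$ assigns a sign to each segment, equal segments being treated separately. Its signature is the signed sum of the degrees of the segments.

\begin{theorem}\label{bounds}
For every irreducible $\pi=Q(\fm)$,
$${\rm rank}\big(H^*(C)\to H^*(C_\xi)\big)\leq\dim\Hom_H(\pi,\C)\leq\dim H^*(C).$$
In particular $\pi$ has a symplectic period if $C_\xi\neq\emptyset$. The upper bound is the number of colourings of $\fm$ of signature $1$, and it is attained if $\pi$ is generic.
\end{theorem}

The generic case contains \cite[Conjecture 1.7]{Mu}. Next, call $\fm$ \emph{regular} if its segments have distinct beginnings and distinct ends. For regular $\fm$, join $\Delta$ to $\Delta'$ if $\Delta$ precedes $\Delta'$ and no segment of $\fm$ both follows $\Delta$ and precedes $\Delta'$. A colouring is \emph{proper} if joined segments have opposite signs.

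\begin{theorem}\label{regular}
Let $\pi=Q(\fm)$ with $\fm$ regular. Then $\dim\Hom_H(\pi,\C)$ is at most the number of proper colourings of signature $1$. Equality holds if $\pi\times\pi$ is irreducible, in particular for every ladder representation.
\end{theorem}

For $\delta$ essentially square integrable, let $U(\delta,t)$ be the Langlands quotient of $\nu^{(t-1)/2}\delta\times\cdots\times\nu^{(1-t)/2}\delta$. By \cite{Ta}, every irreducible unitary representation is a product of such representations.

\begin{theorem}\label{unitary}
Let $\pi=U(\delta_1,t_1)\times\cdots\times U(\delta_r,t_r)$ be an irreducible representation of $G$, and let $a_i$ be the length of the segment of $\delta_i$. Then
$$\dim\Hom_H(\pi,\C)\geq\#\Big\{\varepsilon\in\{\pm1\}^r:\sum_{t_i\text{ odd}}\varepsilon_i\deg\delta_i=1\Big\}.$$
Equality holds if $|a_i-a_j|\geq2$ for any two factors on the same cuspidal line. It also holds if $|t_i-t_j|\geq 2$ for any two such factors.
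\end{theorem}

The inequality can be strict (Example \ref{example}). We do not obtain a purely combinatorial rule for all irreducible representations, or even for all unitary ones. In that generality our answer is Theorem \ref{main}.

The main step of the proof identifies $C_c^\infty(H\backslash G)$, completed at any cuspidal support, with a module defined by the geometry of $E$ (Theorem \ref{structure}). We construct no map between the two. Instead we show that each has two filtrations, and that the existence of both forces a module to be reflexive. It is then determined in codimension one. The same argument describes the effect of the Zelevinsky involution.

Several ideas are borrowed. Playing the left and right Bernstein--Zelevinsky filtrations against each other is due to Chan and Savin \cite{CS2}. Comparison in codimension one goes back to \cite{AJS}. Reading distinction from an Ext module on the dual side, with the help of weights, is the approach of \cite{Sh}. The link between weights and minimal resolutions is that of \cite{BGS}. Generic conormal vectors replace the Arthur ${\rm SL}_2$ as they do in \cite{ABV,CFMMX}.

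Section \ref{prelim} fixes notation. Section \ref{orbits} constructs the filtrations, and Section \ref{schwartz} compares the two modules. Theorems \ref{main} and \ref{bounds} are proved in Section \ref{mult}, and Theorems \ref{regular} and \ref{unitary} in Section \ref{explicit}. Section \ref{conj} contains a conjecture.

\section{Notation and Preliminaries}\label{prelim}

\subsection{Notation}
Write $G_r=\GL_r(F)$, and $\deg\tau=r$ for a representation $\tau$ of $G_r$. Degrees are extended additively to multisets and segments. Parabolic induction $\times$ and Jacquet functors are normalized, and $\tau^{(k)}$ is the $k$th derivative \cite{BZ}. We denote by $\Gamma_r$ the compactly induced Gelfand--Graev representation of $G_r$. Our terminology for segments is that of \cite{Z,Mi}.

Put $\theta(g)={}^tg^{-1}$ and $\cS=C_c^\infty(H\backslash G)$. The automorphism $\theta$ preserves $H$ and takes an irreducible $\pi$ to $\tilde\pi$. Hence Frobenius reciprocity gives
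\begin{equation}\label{frob}
\Ext^i_H(\pi,\C)\cong\Ext^i_H(\tilde\pi,\C)\cong\Ext^i_G(\cS,\pi).
\end{equation}

\subsection{Preliminaries on segments and involutions}\label{invol}
The \emph{type} of an involution $\sigma\in G_V$ is the decomposition $d=(\fs_+,\fs_-)$ of $\fs$ given by its eigenspaces $V_\pm$. Let $Y^c_d$, respectively $Y^a_d$, be the variety of pairs $(\sigma,N)$ in which $\sigma$ has type $d$ and commutes, respectively anticommutes, with $N$. Both are vector bundles over a conjugacy class, so they are smooth.

Choose $\epsilon\in G_V$ acting on each $V_\rho$ by a sign, with opposite signs on $V_\rho$ and $V_{\nu\rho}$. If $\sigma$ has type $d$, write $d^\flat$ for the type of $\epsilon\sigma$. Then
\begin{equation}\label{flat}
Y^c_d\cong Y^a_{d^\flat}\quad\text{over }E.
\end{equation}

The fibre of $Y^c_d$ over $N\in O_\fm$ is a union of conjugacy classes of involutions in the stabilizer $\Aut(N)$. It is smooth as a scheme. The reductive quotient of $\Aut(N)$ is $\prod_\Delta\GL_{\fm(\Delta)}$, where $\fm(\Delta)$ is the multiplicity of $\Delta$. Thus each class is an iterated affine space bundle over a product of Grassmannians. The fibre therefore has only even cohomology, of total dimension the number of colourings of $\fm$ of type $d$.

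\subsection{Preliminaries on completed Bernstein blocks}
Let $\fs=\{\rho_1,\dots,\rho_k\}$. Put $B=\C[[x_1,\dots,x_k]]$, where $x_a$ is a local coordinate on the unramified twists of $\rho_a$, chosen compatibly with twisting by $\nu$. The completion $\cZ=\cZ_\fs$ of the Bernstein centre at $\fs$ is the ring of invariants in $B$ under the permutations preserving $a\mapsto\rho_a$.

A \emph{weight} is a sequence $\bi$ listing the elements of $\fs$. Let $\mathcal F_\bi$ be the variety of pairs consisting of $N\in E$ and an $N$-stable graded flag whose successive quotients, from the bottom, are given by $\bi$. Let $\cL_\bi$ be the direct image on $E$ of its constant sheaf, and put $\cL=\bigoplus\cL_\bi$. Let $R=R_\fs$ be the complexified completion of $\Ext^*_{G_V}(\cL,\cL)$, with idempotents $e(\bi)$. For an equivariant complex $K$ on $E$, let $M(K)$ be the $R$-module obtained in the same way from $\Ext^*_{G_V}(K,\cL)$. We use the following known facts.

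\smallskip
(B1) The algebra $R$ is the completed quiver Hecke algebra \cite{VV}, and is the completion at $\fs$ of the Hecke algebra of the Bernstein block \cite{BK,Ro}; see also \cite[Section 3]{Gu}. It has centre $\cZ$ and finite global dimension. Completion is an exact functor $\tau\mapsto\tau_\fs$ to $R$-modules, and $\Ext^i(\tau,\pi)=\Ext^i_R(\tau_\fs,\pi)$ for irreducible $\pi$ with support $\fs$. Jacquet functors correspond to restriction, and the spaces $e(\bi)\tau_\fs$ are the completed cuspidal Jacquet modules. We write $\times$ for the right adjoint of restriction. The left adjoint is $\times$ with the factors reversed.

\smallskip
(B2) The module $M(\IC_\fm)$ is the projective cover of $Z(\fm)$ \cite[Chapter 8]{CG}. Up to shift and twist, $\IC_\fm$ is a summand of $\cL$, and its stalks and costalks lie in degrees of one parity. Let $\mathbf 1_\fs$ be the constant sheaf on $\{0\}\subset E$. Then $\Gamma_\fs=M(\mathbf 1_\fs)$ is the projective cover of the generic representation, so it is the completion of $\Gamma_{\deg\fs}$ \cite{CS1}. It is free of rank $k!$ over $\cZ$. It is generated by any weight space in which every $\nu\rho$ comes before every $\rho$.

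\smallskip
(B3) Let $K_1*K_2$ be Lusztig's induction, without shifts, with $K_1$ on the subspace and $K_2$ on the quotient. Then $M(K_1*K_2)\cong M(K_2)\times M(K_1)$, and only even shifts of degree occur. This follows by adjunction, because the restriction of $\cL$ is a sum of even shifts of the complexes $\cL_\bi\boxtimes\cL_{\mathbf j}$ \cite{Lu}.

\smallskip
(B4) The algebra $R$ has a $\cZ$-linear involutive automorphism which reverses the order of the positions \cite{KL}. Write $M^t$ for the twist of $M$ by it. As it reverses Jacquet modules, it induces the Zelevinsky involution: $Z(\fm)^t=Q(\fm)$.

\smallskip
Given $d=(\fs_+,\fs_-)$, colour the indices $1,\dots,k$ accordingly, and put $A=A_d=\cZ_{\fs_+}\hat\otimes\cZ_{\fs_-}$. The rings $\cZ\subset A\subset B$ are regular, and each is finite free over the preceding one. Note that $A_{d^\flat}=A_d$.

A \emph{lattice} is an $R\otimes_\cZ A$-module which is finite, torsion-free and of rank $k!$ over $A$. A \emph{link} is a pair of indices $(a,b)$ with $\rho_b=\nu\rho_a$. Suppose a prime $\fP$ of $B$ contains no $x_a-x_{a'}$ with $a\ne a'$ and $\rho_a=\rho_{a'}$. Then $B$ is \'etale over $\cZ$ at $\fP$. So after base change to $B_\fP$ the idempotents $e(\bi)$ split into $k!$ idempotents, indexed by the \emph{orderings} of $\{1,\dots,k\}$.

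\begin{lemma}\label{lattice}
Let $M$ be a lattice, $(a,b)$ a link, and $\fP=(x_a-x_b)$. Then $M\otimes_AB_\fP$ has a unique simple quotient. Either $a$ comes before $b$ in all orderings occurring in that quotient, or it does so in none. In the first case we call $M$ \emph{increasing} at $(a,b)$. Two $A$-reflexive lattices which are increasing at the same links are isomorphic.
\end{lemma}

\begin{proof}
The algebra $R$ acts faithfully on its polynomial representation $\bigoplus_\bi B$. It is generated by the $e(\bi)$, the variables and the crossings. A crossing of equal labels acts by a divided difference. A crossing of distinct labels acts by the transposition, multiplied by the difference of the two variables for one of the two orders of a pair $\rho,\nu\rho$.

Let $\fP$ be a prime of $B$ of height one. If it does not come from a link, these factors become units. Then $R\otimes_\cZ B_\fP$ is the full matrix algebra of size $k!$, and all its lattices are isomorphic.

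If $\fP=(x_a-x_b)$ for a link, the idempotents of two orderings are equivalent as long as $a$ and $b$ are in the same order in both. Passing $a$ across $b$ and back multiplies by $x_a-x_b$. Hence $R\otimes_\cZ B_\fP$ is Morita equivalent to
$$\begin{pmatrix}B_\fP&B_\fP\\ \fP B_\fP&B_\fP\end{pmatrix}.$$
This order has two simple modules. Its lattices in the standard representation form two isomorphism classes, the projective covers of the simple modules. This proves the first assertions.

Let $M,M'$ be as in the last assertion. The $A$-module $\Hom_{R\otimes A}(M,M')$ is reflexive of rank one, hence free. By the above, a generator is an isomorphism at every prime of height one. By reflexivity it is an isomorphism.
\end{proof}

\section{Orbit structures and Mackey theory}\label{orbits}

\subsection{Two filtrations}
For a multiset $\fw$ of cuspidal representations, let $\cZ_{\fw+\nu\fw}\to\cZ_\fw$ be the map which identifies the variable of each element of $\fw$ with that of its twist. It sends the $j$th power sum at $\rho$ to the sum of those at $\rho$ and $\nu^{-1}\rho$. Hence it is surjective.

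A family of $R_{\fw+\nu\fw}$-modules $D_\fw$ is \emph{paired} if $D_\emptyset=\C$ and
\begin{equation}\label{rec}
e(\bi,\nu\rho)D_\fw\cong e(\bi)\big(\Gamma_{\rho}\times D_{\fw-\rho}\big)
\end{equation}
compatibly with the variables, the last variable acting through $\Gamma_\rho$. The right side is zero if $\rho\notin\fw$.

By the geometric lemma and induction, \eqref{rec} is finite free over $\cZ_\rho\hat\otimes\cZ_{\fw-\rho}$. So the centre acts on $D_\fw$ through $\cZ_\fw$, and $D_\fw$ is finite free over $\cZ_\fw$. Also $D_\rho\neq0$, and its only weight is $(\rho,\nu\rho)$.

For $\varepsilon=\pm$ and $\fw$ with $\fw\subset\fs_\varepsilon$ and $\nu\fw\subset\fs_{-\varepsilon}$, put
$$P^\varepsilon_\fw=\Gamma_{\fs_\varepsilon-\fw}\times D_\fw\times\Gamma_{\fs_{-\varepsilon}-\nu\fw}.$$
The ring $A$ acts on it through the finite map
$$A\to A_\fw=\cZ_{\fs_\varepsilon-\fw}\hat\otimes\cZ_\fw\hat\otimes\cZ_{\fs_{-\varepsilon}-\nu\fw}.$$
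The module $P^\varepsilon_\fw$ is finite free over $A_\fw$. Thus, if non-zero, it is a Cohen--Macaulay $A$-module of dimension $k-|\fw|$.

\begin{definition}\label{type}
An $R$-module $M$ is \emph{of type $d$} if it has a commuting action of a noetherian local $\cZ$-algebra $A'$, with a surjection $A'\to A_d$, such that the following holds. For each sign $\varepsilon$, the module $M$ has a finite $A'$-stable filtration whose subquotients are the $P^\varepsilon_\fw$ for some paired family. Each occurs once, $P_\emptyset^\varepsilon$ is the bottom term, and $A'$ acts on the subquotients through $A_d$.
\end{definition}

\subsection{The $p$-adic side}
Let $\cS_m$ be the space of locally constant, compactly supported functions on the set of symplectic forms on $F^{2m}$. It is a representation of $G_{2m}$, isomorphic to its twists by $\theta$ and by powers of $\nu$.

\begin{lemma}\label{restr}
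$\cS\cong\cS_{n+1}|_G$.
\end{lemma}

\begin{proof}
Let $\omega$ be a symplectic form on $F^{2n+1}\oplus Fe$. The radical of its restriction to $F^{2n+1}$ contains a unique $v$ with $\omega(v,e)=1$. Giving $\omega$ amounts to giving $v$, the complementary hyperplane $e^\perp\cap F^{2n+1}$, and a symplectic form on that hyperplane. The group $G$ is transitive on such data, with stabilizer $H$.
\end{proof}

\begin{lemma}\label{deriv}
We have $\cS_m^{(l)}\cong\Gamma_l\times\cS_{m-l}$ for $l\le m$, and $\cS_m^{(l)}=0$ for $l>m$. The Bernstein centre of the factor $G_l$ removed by the derivative acts through its action on $\nu\Gamma_l$.
\end{lemma}

\begin{proof}
The orbits of the parabolic subgroup of type $(2m-l,l)$ on symplectic forms are indexed by the dimension $r$ of the radical of the restriction to $F^{2m-l}$. Each orbit contributes to the Jacquet module a representation compactly induced from a character of the image of its stabilizer in the Levi subgroup. That image and that character are computed in \cite[Proposition 3.2, Corollary 3.3 and (3.1)]{Mi}. The contribution is parabolically induced from the representation
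$$C_c^\infty(G_r)\otimes\cS_{(2m-l-r)/2}\otimes\cS_{(l-r)/2}$$
of $(G_r\times G_{2m-l-r})\times(G_{l-r}\times G_r)$. The two copies of $G_r$ act on $C_c^\infty(G_r)$ by left translation and by $\theta$-twisted right translation, the second with a twist by $\nu$.

For $j>0$ the Whittaker coinvariants of $\cS_j$ vanish (\cite{HR}, \cite[Proposition 1]{OS3}). So only $r=l$ contributes to the derivative. Finally, the Whittaker coinvariants of $C_c^\infty(G_l)$ on one side are $\Gamma_l$ on the other.
\end{proof}

Take $l=\deg\rho$ and complete the action of the centre of $G_l$ at $\nu\rho$. By induction, the completion of $\cS_m$ vanishes except at supports of the form $\fw+\nu\fw$, and these completions form a paired family. The same induction without completion shows that the cuspidal Jacquet modules of a Bernstein component of $\cS_m$ are finite over the centre. So these components are finitely generated.

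\begin{proposition}\label{padic}
The Bernstein components of $\cS$ are finitely generated. We have $\cS_\fs=\bigoplus_d\cS_d$, where $d$ runs over the types of signature $1$ and $\cS_d$ is of type $d$.
\end{proposition}

\begin{proof}
The restriction to $G$ of a smooth representation $\tau$ of $G_{2n+2}$ has a functorial filtration with subquotients $\nu^{1/2}\tau^{(l)}\times\Gamma_{l-1}$, $l\geq1$, the largest $l$ being at the bottom \cite{BZ,CS2}. By Lemmas \ref{restr} and \ref{deriv}, $\cS$ has a filtration with subquotients
$$\Gamma_l\times\cS_{n+1-l}\times\Gamma_{l-1},\qquad l=n+1,\dots,1.$$
This gives finite generation. The filtration is stable under the Bernstein centre of $G_{2n+2}$, which commutes with $G$.

The completion at $\fs$ of the $l$th subquotient is the sum of the $P^+_\fw$ over all $d$ of signature $1$ and all $\fw$ of degree $n+1-l$. By the second part of Lemma \ref{deriv}, the centre of $G_{2n+2}$ acts on $P^+_\fw$ through its completion $\cZ'$ at
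$$\nu^{-1/2}\fs_++\nu^{1/2}\fs_+,$$
and it does so by the surjection $\cZ'\to\cZ_{\fs_+}$. This support determines $d$. So the finite $\cZ$-module $\cS_\fs$ splits into summands $\cS_d$ under the centre of $G_{2n+2}$.

Put $A'=\cZ'\hat\otimes\cZ$. It surjects onto $A_d$, since the power sums for $\fs_-$ are the differences of those for $\fs$ and $\fs_+$. We have obtained the filtration of $\cS_d$ for $\varepsilon=+$.

The automorphism $\theta$ of $G_{2n+2}$ preserves $G$ and $\cS_{n+1}$. It replaces supports by their contragredients and reverses products. It therefore takes $\cS_{\tilde d}$ to $\cS_d$, and takes the filtration just constructed to one for $\varepsilon=-$.
\end{proof}

\subsection{The dual side}
Let $K_d$ be the direct image with compact supports on $E$ of the constant sheaf on $Y^a_d$, and put $M_d=M(K_d)$. The ring $A_d$ acts on $M_d$ by the Chern classes of the graded pieces of $V_\pm$.

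\begin{proposition}\label{dual}
The module $M_d$ is of type $d$. Moreover $\Ext^j_{G_V}(K_d,\cL)$ vanishes for odd $j$, and is of Hodge type $(j/2,j/2)$ for even $j$.
\end{proposition}

\begin{proof}
Up to an even shift and the corresponding twist, $\Ext^*_{G_V}(K_d,\cL_\bi)$ is the equivariant Borel--Moore homology of $Y_d^a\times_E\mathcal F_\bi$. The group $G_V$ has finitely many orbits on pairs consisting of an involution and a flag. Over each orbit, the compatible operators $N$ form a vector bundle. The rational cohomology of a classifying space is even and pure of Tate type, so the second assertion follows.

For the first assertion we work with quotient stacks. A \emph{pairing} on $(V,N)$ is a graded decomposition $V=W\oplus W^\sharp$ such that $NW\subset W^\sharp$ and $N$ maps $W^\sharp$ isomorphically onto $W$. Let $J_\fw$ be the direct image with compact supports of the constant sheaf on the space of pairings in which $W$ has support $\fw$.

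We claim that the modules $D_\fw=M(J_\fw)$ form a paired family. Take a pairing, and a graded hyperplane $V'\supset NV$ whose quotient has degree $\nu\rho$. Then $V'=W\oplus W_1^\sharp$. The subspace $V_1=NW_1^\sharp\oplus W_1^\sharp$ is $N$-stable and carries a pairing, and $V'/V_1$ is a line of degree $\rho$. Conversely, from $(V',N)$ and the paired subspace $V_1$ we recover $W=N^{-1}(W_1^\sharp)\subset V'$, and then $W^\sharp$ as a copy of $W$. This is an equivalence of stacks. Adding a flag in $V'$ gives
$$e(\bi,\nu\rho)M(J_\fw)\cong e(\bi)M(J_{\fw-\rho}*\mathbf 1_\rho),$$
which is \eqref{rec} by (B3). It also shows that $D_\fw$ lies in even degrees.

Now stratify $Y_d^a$ by the support $\fw$ of $W=NV_-$. The stratum $\fw=\emptyset$ is closed. On a stratum put
$$V'=\ker(N|V_-)\ \subset\ V''=W\oplus V_-.$$
These subspaces are $N$-stable, $N$ vanishes on $V'$ and on $V/V''$, and $V''/V'$ carries a pairing.

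Conversely, such data determine $V_-$, as the preimage of the second summand of the pairing, and so they determine $W=NV_-$. We have $N^{-1}(V_-)\cap V_-=V'$ and $N^{-1}(V_-)+V_-=V$. Hence the choices of $V_+$ are the graded complements to $V'$ in $N^{-1}(V_-)$ which contain $W$. They form an affine space of constant dimension.

So the stratum contributes an even shift of $\mathbf 1_{\fs_--\nu\fw}*J_\fw*\mathbf 1_{\fs_+-\fw}$ to $K_d$. By (B3) the corresponding module is $P^+_\fw$, with the stated action of $A_d$. It lies in even degrees, so the long exact sequences of the stratification break into short ones. This gives the filtration for $\varepsilon=+$. Replacing $\sigma$ by $-\sigma$ gives the other one.
\end{proof}

\section{Analysis of the Schwartz space}\label{schwartz}

\begin{proposition}\label{reflexive}
Let $M$ be a module of type $d$. Then $A'$ acts on $M$ through $A$, and $M$ is a reflexive lattice. It is increasing at a link $(a,b)$ if and only if $a$ and $b$ have opposite colours.
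\end{proposition}

\begin{proof}
\emph{Step 1: a depth estimate.} The kernel of $A'\to A$ acts nilpotently on $M$, so we may localize $M$ at a prime $\mathfrak p$ of $A$. Let $h$ be its height, and choose $\fP\subset B$ above it. Call a link $(a,b)$ an \emph{$\varepsilon$-link} if $a$ has colour $\varepsilon$, $b$ has colour $-\varepsilon$, and $x_a-x_b\in\fP$. Let $r_\varepsilon$ be the largest number of pairwise disjoint $\varepsilon$-links.

If $(P_\fw^\varepsilon)_{\mathfrak p}\ne0$, then $|\fw|\le r_\varepsilon$ and this module has depth $h-|\fw|$. The two filtrations give
\begin{equation}\label{depth}
{\rm depth}\,M_{\mathfrak p}\geq h-\min(r_+,r_-).
\end{equation}

Consider the graph formed by $r_+$ disjoint $+$-links and $r_-$ disjoint $-$-links. A vertex of colour $\varepsilon$ can only be the lower end of an $\varepsilon$-link and the upper end of a $(-\varepsilon)$-link. So each component is a path along which the exponent of $\nu$ increases. As there are no cycles, the linear forms $x_a-x_b$ attached to the edges are independent. Thus
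\begin{equation}\label{forest}
r_++r_-\le h.
\end{equation}

By \eqref{depth} and \eqref{forest}, the depth is at least $1$ if $h\geq1$. So $M$ embeds in its generic fibre, which is that of $P^+_\emptyset$. Hence $A'$ acts through $A$ and $M$ is a lattice. If $h\geq2$ the depth is at least $2$, except possibly when $h=2$ and $r_+=r_-=1$.

\emph{Step 2: the remaining primes.} Here $\fP$ is generated by the linear forms of one $+$-link and one $-$-link. The two links are disjoint, or they form a path $\rho,\nu\rho,\nu^2\rho$. In either case $B$ is \'etale over $\cZ$ at $\fP$, and we extend scalars to $B_\fP$. For each $\varepsilon$ we get an exact sequence
$$0\to P^\varepsilon_\emptyset\to M\to P^\varepsilon\to0,$$
where $P^\varepsilon=P^\varepsilon_\fw$ with $|\fw|=1$. Since $P_\emptyset^\varepsilon$ is free, the local cohomology module $T=H^1_\fP(M)$ embeds in both $H^1_\fP(P^+)$ and $H^1_\fP(P^-)$.

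Suppose $T\neq0$. Induction is exact and commutes with localization, so it commutes with local cohomology. By Frobenius reciprocity, the submodule $T$ of $H^1_\fP(P^+)$ has an ordering which occurs in the inducing module
$$\Gamma_{\fs_+-\rho}\hat\otimes D_\rho\hat\otimes\Gamma_{\fs_--\nu\rho}.$$
In such an ordering all indices of colour $+$ come before all indices of colour $-$. But in every ordering of $P^-$ the lower end of the $-$-link, which has colour $-$, comes before its upper end, which has colour $+$. The same then holds for $H^1_\fP(P^-)$, a contradiction.

So $T=0$ and the depth is $2$. Thus $M$ is torsion-free and satisfies Serre's condition $(S_2)$, which means that it is reflexive.

\emph{Step 3: the links.} Let $\fP=(x_a-x_b)$ for a link $(a,b)$. Suppose the colours differ, with $a$ of colour $\varepsilon$. Then at $\fP$ the module $M$ surjects onto the non-zero module $P^\varepsilon_{\rho_a}$, in whose orderings $a$ comes before $b$. So $M$ is increasing at $(a,b)$.

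Suppose the colours agree. Then at $\fP$ we have $M=\Gamma_{\fs_+}\times\Gamma_{\fs_-}$. By (B1) and (B2), this module is generated by orderings in which $b$ comes before $a$. So $M$ is not increasing at $(a,b)$.
\end{proof}

\begin{theorem}\label{structure}
For every cuspidal support $\fs$ of $G$ we have $\cS_\fs\cong\bigoplus_dM_d$, the sum being over the types of signature $1$. For every type $d$ we have $M_d^t\cong M_{d^\flat}$.
\end{theorem}

\begin{proof}
By Propositions \ref{padic}, \ref{dual} and \ref{reflexive}, the modules $\cS_d$ and $M_d$ are reflexive lattices which are increasing at the same links. By Lemma \ref{lattice} they are isomorphic.

Twisting by $t$ reverses orderings. So $M_d^t$ is a reflexive lattice which is increasing exactly at the links whose ends have the same colour for $d$. These are the links whose ends have opposite colours for $d^\flat$. Apply Lemma \ref{lattice} again.
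\end{proof}

\section{Analysis of the multiplicities: proofs of Theorems \ref{main} and \ref{bounds}}\label{mult}

We use equivariant mixed Hodge modules \cite{Sa,Ac}. Call a complex $K$ on $E$ \emph{Ext-pure} if $\Ext^j_{G_V}(K,\cL)$ is zero for odd $j$ and of Hodge type $(j/2,j/2)$ for even $j$.

Let $K$ be Ext-pure. Homogeneous generators of $M(K)$ are Hodge classes, so they lift to morphisms of complexes of mixed Hodge modules. We obtain a morphism $f:K\to K^0$ such that $M(K^0)\to M(K)$ is a projective cover. Here $K^0$ is a sum of shifts and twists of the $\IC_\fm$, and is pure of weight $0$. By (B2), the number of its summands attached to $\fm$ is $\dim\Hom_R(M(K),Z(\fm))$.

\begin{lemma}\label{weights}
The map $\pH^j(K)\to\pH^j(K^0)$ is surjective, and its kernel has weights $<j$. For all $i\ge0$,
$$\dim\Ext^i_R(M(K),Z(\fm))=\sum_j\big[\Gr^W_{j-i}\,\pH^j(K):\IC_\fm\big].$$
\end{lemma}

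\begin{proof}
Complete $f$ to a triangle $K\to K^0\to K'$. Then $K'$ is Ext-pure, and $M(K')$ is the kernel of the projective cover. If $M(K)$ is projective then $M(K')=0$. In that case $K'=0$, because the $\IC_\fm$ generate the equivariant derived category, and the lemma is clear.

In general we use induction on the projective dimension, so the lemma holds for $K'\to K'^0$. The composite $K^0\to K'^0$ induces a map into the radical of $M(K^0)$. Hence it has no non-zero component between summands in the same perverse degree, and it vanishes on perverse cohomology.

It follows that $\pH^j(K^0)\to\pH^j(K')$ lands in the part of weights $<j$. Its source is pure of weight $j$, so it is zero. We obtain exact sequences
$$0\to\pH^{j-1}(K')\to\pH^j(K)\to\pH^j(K^0)\to0.$$
They give the first assertion and the formula for $i=0$. For $i\geq1$ use $\Ext^i_R(M(K),Z(\fm))=\Ext_R^{i-1}(M(K'),Z(\fm))$.
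\end{proof}

\begin{lemma}\label{milnor}
Let $K=K_d$, and let $N\in O_\fm$, $\mathsf B$ and $\mathsf F$ be as in the introduction. Write $K_N=H^*(\mathsf B,K)$ for the stalk. Then $\dim\Hom_R(M_d,Z(\fm))$ is the dimension of the kernel of $K_N\to H^*(\mathsf F,K)$.
\end{lemma}

\begin{proof}
Put $\mu(K)=H^*(\mathsf B,\mathsf F;K)$. The kernel in question is the image of $\mu(K)\to K_N$. As $\xi$ is generic, $\mu$ is an exact functor on perverse sheaves constructible for the orbits, and is concentrated in degree $-\dim O_\fm$ on them \cite{GM}, \cite[Section 10.3]{KS}. For $\fm'\neq\fm$, the stalk of $\IC_{\fm'}$ at $N$ vanishes in that degree. So $\mu(\IC_{\fm'})\to(\IC_{\fm'})_N$ is zero, whereas for $\fm'=\fm$ it is an isomorphism of lines. Therefore $\mu(K^0)\to K^0_N$ has rank $\dim\Hom_R(M_d,Z(\fm))$.

By Lemma \ref{weights} and exactness, $\mu(K)\to\mu(K^0)$ is surjective. It remains to show that $K_N\to K^0_N$ is injective.

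The stalks of $K$ are even, by \S\ref{invol} and \eqref{flat}. The costalks of $\IC_\fm$ lie in one parity, and the stabilizers are connected. So the connecting maps for the stratification by orbits vanish, and the equivariant spectral sequence on $O_\fm$ degenerates. Hence restriction to $N$ maps $\Ext^*_{G_V}(K,\IC_\fm)$ onto the dual of $K_N$. Every element of this Ext group factors through $f$, so $f$ is injective on $K_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{frob}, (B1), (B4) and Theorem \ref{structure},
\begin{align*}
\Ext^i_H(Z(\fm),\C)&\cong\bigoplus_d\Ext^i_R(M_d,Z(\fm)),\\
\Ext^i_H(Q(\fm),\C)&\cong\bigoplus_d\Ext^i_R(M_{d^\flat},Z(\fm)),
\end{align*}
where $d$ runs over the types of signature $1$. The complexes $K_d$ are Ext-pure by Proposition \ref{dual}, and $p_!\Q_Y=\bigoplus_dK_{d^\flat}$ by \eqref{flat}. Now apply Lemmas \ref{weights} and \ref{milnor}. Since $\mathsf B$ and $\mathsf F$ are compact, the cohomology of $p_!\Q_Y$ over them is the compactly supported cohomology of their preimages.
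\end{proof}

From now on $p$ may denote the projection of $Y^c_d$ for a type $d$ of any signature, and $C$ and $C_\xi$ are defined accordingly.

\begin{proposition}\label{gysin}
For generic $\xi$ the variety $C_\xi$ is smooth, and the image of the Gysin map $H_c^*(C_\xi)\to H^*_c(C)$ restricts to zero on $p^{-1}\mathsf F$.
\end{proposition}

\begin{proof}
Let $Y_0$ be the preimage of the normal slice. By equivariance $p$ is transverse to the slice, so $Y_0$ is smooth near $C$. The function $g(\sigma,N')={\rm tr}\,\xi(N'-N)$ on $Y_0$ vanishes on $C$. So $dg$ defines a section $s_\xi$ of the conormal bundle of $C$ in $Y_0$.

The image of $dp$ at $(\sigma,N)$ is $T_NO_\fm+E^\sigma$. Hence $s_\xi(\sigma)=0$ if and only if $\xi$ annihilates $E^\sigma$, that is, $\sigma\xi=-\xi\sigma$. The zero set of $s_\xi$ is therefore $C_\xi$.

The fibre $C$ is smooth as a scheme, so $dp$ is injective on its normal bundle. Thus the sections $s_\xi$ generate the conormal bundle as $\xi$ varies. By Bertini's theorem a generic one is transverse to the zero section. Near a point of $C_\xi$ there are then analytic coordinates $(y,z,w)$ in which
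$$C=\{y=0\},\qquad C_\xi=\{y=z=0\},\qquad g=y_1z_1+\cdots+y_cz_c.$$
At the other points of $C$ the function $g$ is a submersion.

Consider on $C$ the triangle $\phi_g\to\Q_C\to\psi_g$ of vanishing and nearby cycles. The first term is supported on $C_\xi$, so the first map factors through $\iota_*\iota^!\Q_C$, where $\iota:C_\xi\to C$ is the inclusion. Locally $\phi_g$ is generated by the Thom class of $\{y=-\bar z\}$, and this real submanifold meets $C$ transversally along $C_\xi$. So $\phi_g\to\iota_*\iota^!\Q_C$ is an isomorphism.

Hence the image of the Gysin map dies in $H^*_c(C,\psi_g)$. The restriction to $p^{-1}\mathsf F$ factors through that group, by the natural map $p_!\psi_g\to\psi_\xi p_!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
The Gysin map is Poincar\'e dual to restriction from $C$ to $C_\xi$. So the two bounds follow from Theorem \ref{main} and Proposition \ref{gysin}. The dimension of $H^*(C)$ was found in \S\ref{invol}. If $\pi$ is generic then $O_\fm$ is open, and $\mathsf F$ is empty.
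\end{proof}

\section{Analysis in the regular and unitary cases}\label{explicit}

Suppose that no segment is repeated in $\fm$. The components $C_c$ of $C$ are then indexed by the colourings $c$, and their fundamental classes form a basis of $H^{BM}_*(C)$. The dual of the kernel in Theorem \ref{main} is
$$T={\rm coker}\big(H^{BM}_*(p^{-1}\mathsf F)\to H_*^{BM}(p^{-1}\mathsf B)\cong H^{BM}_*(C)\big).$$
We use this notation for any type $d$.

On a fixed cuspidal line we write segments as intervals of integers. Let $\Delta=[a,b]$ precede $\Delta'=[a',b']$. Call them \emph{adjacent} in $\fm$ if no third segment $[a'',b'']$ of $\fm$ satisfies
\begin{equation}\label{box}
a<a''\le a',\ b<b''\le b'\qquad\text{or}\qquad a\le a''<a',\ b\le b''<b'.
\end{equation}
For regular $\fm$ these are the joined pairs of the introduction. If $\Delta$ and $\nu\Delta$ both belong to $\fm$, they are adjacent.

\begin{lemma}\label{cover}
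Suppose that $c$ gives the same sign to adjacent segments $\Delta,\Delta'$. Then $T$ satisfies a relation $\sum n_{c'}[C_{c'}]=0$ with $n_{c'}\geq0$ and $n_c>0$. We have $[C_c]=0$ in $T$ in each of the following cases:
\begin{enumerate}
\item $\fm$ is regular;
\item $\Delta'=\nu\Delta$ and $\Delta\cup\Delta'\notin\fm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $(V,N)$ into segments, and let $\sigma$ act on them by the signs $c$. Say $\Delta$ and $\Delta'$ have sign $+$. The normal space to $O_\fm$ has one basis vector for each linked pair of segments, representing their non-split extension. Take the slice spanned by these vectors, and let $u$ be the one for $(\Delta,\Delta')$.

For $z\neq0$, the multisegment $\fm^*$ of $N+zu$ is obtained from $\fm$ by replacing $\Delta,\Delta'$ with $\Delta\cup\Delta'$ and $\Delta\cap\Delta'$. The operator $N+zu$ commutes with $\sigma$. Let $C_z$ be the component through $\sigma$ of its fibre. Its dimension is
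$$\dim\Hom(V_+,V_-)+\dim\Hom(V_-,V_+),$$
where we count graded maps commuting with $N+zu$.

Now $\Hom([a'',b''],[s,t])$ is a line if $a''\le s\le b''\le t$, and is zero otherwise. It follows that the replacement changes the dimension of the space of maps from or to $[a'',b'']$ only if \eqref{box} holds. Hence $\dim C_z=\dim C_c$.

As $\xi$ is generic, the line $N+\C u$ meets $\mathsf F$. So the limit of the cycles $C_z$ as $z\to0$ is zero in $T$. This limit is an effective cycle of dimension $\dim C_c$ whose support contains $\sigma$. It therefore contains $C_c$ with positive multiplicity, and its class is a relation of the stated form.

Suppose $n_{c'}\neq0$, and let $\fm'_\pm$ be the parts of $\fm$ defined by $c'$. Then $c'$ has the same type as $c$. If $\fm$ is regular, the characteristic functions of its segments are linearly independent, so $c'=c$.

In case (2), let $r_I$ count the segments containing an interval $I$. This is the rank of a power of the operator, so $r_I(\fm'_\pm)\le r_I(\fm^*_\pm)$. Also $r_I(\fm^*)-r_I(\fm)$ is $1$ for $I=\Delta\cup\Delta'$ and $0$ for all other $I$. So either $\fm'_+=\fm_+^*$ or $\fm'_-=\fm^*_-$. The first is excluded because $\Delta\cup\Delta'\notin\fm$, and the second gives $c'=c$.
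\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
By Lemma \ref{cover}(1), $T$ is spanned by the proper colourings. This is the upper bound.

Suppose $\pi\times\pi$ is irreducible. By the Zelevinsky involution, so is $Z(\fm)\times Z(\fm)$. The main theorem of \cite{LM} says that for regular $\fm$ this holds if and only if $G_V$ has an open orbit on the conormal bundle of $O_\fm$. Ladders satisfy these conditions \cite{LM}. So $\xi$ lies in an open orbit of $\Aut(N)$ on the conormal space.

We claim that some involution $\sigma\in\Aut(N)$ anticommutes with $\xi$. This is clear if $\xi=0$. Otherwise the open orbit is stable under scalars, so the stabilizer of the line $\C\xi$ surjects onto $\C^\times$. The kernel is the unit group of an algebra, hence connected. So the surjection is split by a cocharacter, and we take its value at $-1$.

After conjugation, $\sigma$ acts on the segments by a colouring $c_0$, of some signature. It is the only colouring of its type. By Proposition \ref{gysin} and Lemma \ref{cover}(1) for that type, $c_0$ is proper.

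Every proper colouring is obtained from $c_0$ by changing signs on some connected components of the graph of $\fm$. Segments in different components are not linked, so $\xi$ is block diagonal with respect to the components. Hence all the resulting involutions anticommute with $\xi$. Thus $C_\xi$ meets $C_c$ for every proper $c$ of signature $1$, and Theorem \ref{bounds} gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
Twist the factors of $\pi$ by independent unramified characters. For generic twists they lie on different cuspidal lines, and Theorem \ref{regular} applies. The graph is a union of $r$ paths. The two proper colourings of the $i$th path have signature $\pm\deg\delta_i$ if $t_i$ is odd, and $0$ if $t_i$ is even. So the generic multiplicity is the number in the statement.

The Bernstein components of $\cS$ are finitely generated, hence finitely presented. So the dimension of $\Hom_G(\cS,\,\cdot\,)$ is upper semicontinuous in this algebraic family. This proves the inequality.

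The Langlands multisegment of $U(\delta_i,t_i)$ is a chain $\Delta,\nu\Delta,\dots$ of $t_i$ segments of length $a_i$. Under the first hypothesis no segment of $\fm$ is repeated, and Lemma \ref{cover}(2) applies to each consecutive pair in each chain. So $T$ is spanned by the colourings of signature $1$ which alternate along each chain, and equality follows.

Under the second hypothesis we use the Zelevinsky form of Theorem \ref{main}, together with \eqref{flat}. The $i$th chain now has $a_i$ segments of length $t_i$ \cite{Ta}. By the same lemma, we need only count colourings for which $\epsilon\sigma$ alternates along each chain. Then $\sigma$ alternates within each segment, and has the same sign at the beginnings of all segments of a chain. So the $i$th chain again contributes $\pm\deg\delta_i$ or $0$ to the signature, according to the parity of $t_i$.
\end{proof}

\begin{example}\label{example}
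Let $\rho$ be a unitary cuspidal representation of degree $e\geq2$. Let $\delta_a$ be the square integrable representation attached to the segment of length $a$ centred at $\rho$, and let $\chi$ be a unitary character of $F^\times$. For $a\geq1$ put
$$\pi=U(\delta_a,2)\times\delta_{a+1}\times\delta_{a-1}\times\chi,$$
omitting $\delta_0$. The equation $\pm(a+1)e\pm(a-1)e\pm1=1$ has no solution, so the bound in Theorem \ref{unitary} is $0$. We claim that $\dim\Hom_H(\pi,\C)=1$.

The only linked segments are the segments $\Delta,\nu\Delta$ of the first factor. So the slice is a line and $\mathsf F$ is a point. There are two colourings of signature $1$. In both, $\chi$ has sign $+$, the segments $\Delta,\nu\Delta$ have a common sign, and their union and intersection have the opposite sign.

At the point $\mathsf F$ the union and the intersection each occur twice, and signature $1$ forces each to occur with both signs. So $p^{-1}\mathsf F$ is connected. By the proof of Lemma \ref{cover}, it has the same dimension as both components of $C$, and its fundamental class has non-zero image in $H_*^{BM}(C)$. That space is two-dimensional and lies in a single degree. Hence $\dim T=1$.
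\end{example}

\section{A conjecture for the unitary case}\label{conj}

In Example \ref{example} the additional linear form comes from factors whose segments have consecutive lengths. The hypotheses of Theorem \ref{unitary} also exclude equal lengths, because Lemma \ref{cover} does not treat repeated segments. We expect that this second restriction is unnecessary.

\begin{conjecture}
Equality holds in Theorem \ref{unitary} if $|a_i-a_j|\neq1$ for any two factors on the same cuspidal line. It also holds if $|t_i-t_j|\neq1$ for any two such factors.
\end{conjecture}

This is true if all $t_i=1$ or all $a_i=1$, since the Milnor fibre is then empty in one of the two forms of Theorem \ref{main}.

\end{document}
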